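# Uniform and full Mordell–Lang theorems in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a subvariety of a semiabelian variety $G$ in characteristic $p$, and let $\Gamma\subset G$ be a subgroup of finite rank $r$. When $G$ is defined over $\mathbb F_{p^e}$, we show that $X\cap\Gamma$ is described by at most $(2^{r+1}e)^c$ Frobenius families. The constant $c$ depends only on dimensions and degrees, and not on $p$. For arbitrary $G$, we prove the full Mordell–Lang conjecture of Abramovich and Voloch, and deduce the structure of $X\cap\Gamma$.

## 1. Introduction

Throughout, $K$ is an algebraically closed field of characteristic $p$, and $k=\overline{\mathbb F}_p\subset K$. The rank of $\Gamma$ is $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$.

### Previous results

Let $G$ be defined over a finite field, with Frobenius endomorphism $F$. For finitely generated $F$-stable $\Gamma$, Moosa and Scanlon [MS] proved that $X\cap\Gamma$ is a finite union of *$F$-sets*: translates of sums of Frobenius orbits and a subgroup. Ghioca [G1] stated the same for all finitely generated $\Gamma$. That statement needs modification, because the $F$-sets cannot always be taken inside $\Gamma$. Corrected descriptions were developed in [GY], [G2] and [XY]. Ghioca and Moosa [GM] treated division groups, and effective results appear in [DM] and [BGM].

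These results do not bound the number of $F$-sets in terms of degree and rank. Koymans and Pagano [KP], improving on Voloch, obtained such a bound, independent of $p$, for the curve $x+y=1$ in $\mathbb G_m^2$. In characteristic zero, uniform bounds are known in general [ESS, GGK, HLY].

Now let $G$ be arbitrary. An irreducible $X\subset G$ is *special* if $X=\gamma+h^{-1}(X_0)$. Here $\gamma\in G(K)$, the map $h:G_1\to G_0$ is a surjective homomorphism from a semiabelian subvariety of $G$, and both $G_0$ and $X_0\subset G_0$ are defined over $k$. The *full Mordell–Lang conjecture* [AV] says that $X$ is special whenever $X\cap\Gamma$ is dense in $X$ for some $\Gamma$ of finite rank. We use two known results.

* **Hrushovski [H].** The conjecture holds for finitely generated $\Gamma$, and for its prime-to-$p$ division group.
* **Ghioca–Moosa [GM].** The conjecture follows from the case where $G$ is defined over a finitely generated field $L$ and $\Gamma\subset G(L^{\rm per})$, with $L^{\rm per}$ the perfect closure.

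The conjecture was also known for curves and for $G$ defined over $k$ [GM], and for classes of abelian varieties $A$ with $A(L^{\rm per})$ finitely generated [R, Am]. That group is not always finitely generated, even when $A$ is ordinary without isotrivial factors (Helm; see [Am]). To my knowledge the general case has remained open.

### New results

Let $G$ be defined over $\mathbb F_q$, so that $F$ is a bijection of $G(K)$. Take a semiabelian subvariety $H$ and points $a_0,\dots,a_s\in G(K)$. Let $V_j$ be the smallest $k$-subvariety containing $a_j$. For $\nu\in\mathbb Z^s$ put
$$Y_\nu=\{\zeta\in G(k):\ a_0+\zeta+F^{\nu_1}V_1+\dots+F^{\nu_s}V_s+H\subset X\}.$$
This is a closed, possibly empty, subset of $G(k)$. It is periodic in $\nu$, since the $V_j$ are defined over a finite field. We call
$$\mathcal F=\bigcup_{\nu\in\mathbb Z^s}\bigl(a_0+F^{\nu_1}a_1+\dots+F^{\nu_s}a_s+Y_\nu+H\bigr)\subset X$$
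a *Frobenius family in $X$*, of *length* $s+\dim H$.

We say that $(G,X)$ has *complexity at most $\Delta$* if:

* $G$ is locally closed in $\mathbb P^\Delta_{\mathbb F_q}$;
* the closure of $G$, its boundary, and $X\subset G_K$ are cut out by forms of degree at most $\Delta$;
* addition and inversion are given locally by forms of degree at most $\Delta$.

**Theorem A.** *For every $\Delta$ there is $c=c(\Delta)$ with the following property. Let $p$ be any prime and $G$ a semiabelian variety over $\mathbb F_{p^e}$. Let $X\subset G_K$ be closed, with $(G,X)$ of complexity at most $\Delta$. Let $\Gamma\subset G(K)$ be any subgroup of finite rank $r$. Then*
$$X\cap\Gamma=\bigcup_{j=1}^J(\mathcal F_j\cap\Gamma),\qquad J\le(2^{r+1}e)^c,$$
*where the $\mathcal F_j$ are Frobenius families in $X$ of length at most $\dim X$.*

**Theorem B.** *Let $G$ be any semiabelian variety over $K$, and let $\Gamma\subset G(K)$ have finite rank. If $X\subset G$ is irreducible and $X\cap\Gamma$ is dense in $X$, then $X$ is special.*

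Theorem A makes the finiteness in [MS, G1, GM] uniform, and its proof does not use those results. The constant $c$ is not explicit. Theorem B removes both hypotheses of [G1], namely that $G$ is defined over a finite field and that $\Gamma$ is finitely generated; see Corollary C. Corollary D extends the uniformity of [KP] to any number of variables.

The sets $Y_\nu$ are needed, as $\Gamma=G(k)$ shows. So is the dependence on $e$: the points $(t,1-t)^{p^n}$ on $x+y=1$ require $e$ families. If $\Gamma$ is finitely generated, the relevant points of $Y_\nu$ are, modulo $H$, rational over one finite field. Theorem A then writes $X\cap\Gamma$ as the intersection of $\Gamma$ with a finite union of $F$-sets contained in $X$, with exponents in $\mathbb Z$.

The use of the fields $K^{p^m}$ and of logarithmic derivatives goes back to Abramovich–Voloch, Buium and Hrushovski. Lemma 3 below is a variant of Kolchin's theory of $G$-primitives [Ko].

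## 2. Tools

We use the following standard facts about a semiabelian variety $G$ of dimension $g$.

* **(S1)** If $G$ is defined over an algebraically closed field, then so are its torsion points and semiabelian subvarieties, and homomorphisms between two such varieties. There are only countably many such subvarieties and homomorphisms.
* **(S2)** Multiplication by $N$ is surjective of degree at most $N^{2g}$. A finitely generated subgroup of rank at most $r$ can be generated by $r+2g$ elements.
* **(S3)** If $G$ is defined over $L$, of characteristic $p$, then $pG(L^{1/p})\subset G(L)$.

When $K=\overline{k(t_1,\dots,t_d)}$, let $K_0$ be the separable closure of $k(t_1,\dots,t_d)$. Put $K_m=K_0^{p^m}$ for $m\in\mathbb Z$, and $K_\infty=k$. Then $\bigcup K_m=K$ and $\bigcap_{m\in\mathbb Z} K_m=k$. The *level* $\ell(y)\in\mathbb Z\cup\{\infty\}$ of an element or point is the largest $m$ for which it is $K_m$-rational. We write $\varphi$ for the automorphism $u\mapsto u^p$.

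Let $\operatorname{loc}(y/L)$ be the smallest closed set cut out over $L$ and containing $y$. We call $y\in G$ *rigid over $L$* if this set has finite stabilizer.

**Lemma 1.** *Let $G$ be defined over an algebraically closed field $C\subset L$, and let $y$ be rigid over $L$. Then $y$ is rigid over every $L'\supset L$. If $L=C$, the image of $y$ under an isogeny over $C$ is rigid over $C$.*

*Proof.* The connected stabilizer $H$ of $\operatorname{loc}(y/L')$ is defined over $C$. The condition $z+H\subset\operatorname{loc}(y/L)$ is closed over $L$ and holds for $z=y$. So $H$ stabilizes $\operatorname{loc}(y/L)$, and $H=0$. For an isogeny $h$, note that $\operatorname{loc}(y/C)$ is a component of $h^{-1}\operatorname{loc}(h(y)/C)$. ∎

Fix a projective embedding of $G$ over an algebraically closed field $C$, and a degree $D$. Consider tuples $f$ of forms of degree $D$, of length equal to the dimension of the space of such forms. Let $Z_f\subset G$ be the zero set of $f$.

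**Lemma 2 (barycentres).** *There are $N\ge1$ and a constructible map $\beta$ over $C$, defined on those $f$ for which $Z_f$ is nonempty with finite stabilizer, such that $\beta(f)\in G(C(f))$ and*
$$Z_{f'}=Z_f+b\ \Longrightarrow\ \beta(f')=\beta(f)+Nb.$$

*Proof.* "$Z_f$ and $Z_{f'}$ are translates" is a definable equivalence relation. By elimination of imaginaries for algebraically closed fields, its classes are the fibres of a definable map. A nonempty fibre over $o$ has a point algebraic over $C(o)$. By compactness, some $C$-definable set $S$ meets every class in a finite nonempty set.

The set $J(f)=\{b:Z_f-b=Z_{f'}\text{ for some }f'\in S\}$ is nonempty, has bounded finite size, and is equivariant under translation. Let $N$ be a common multiple of these sizes, and put
$$\beta(f)=\frac N{|J(f)|}\sum_{b\in J(f)}b.$$
A definable function is piecewise rational in a fixed $p$-power root of its arguments (rational, in characteristic zero). By (S3), multiplying $\beta$ and $N$ by a power of $p$ gives $\beta(f)\in G(C(f))$. ∎

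Next let $\mathcal L$ be a field and $\varepsilon$ a finite tuple of variables. Let $\tau:\mathcal L\to\mathcal L[[\varepsilon]]$ be a ring homomorphism with $\tau(u)\equiv u\bmod(\varepsilon)$. Assume that $\kappa=\{u:\tau(u)=u\}$ is algebraically closed. A subset of $\mathcal L$ is *stable* if, with $u$, it contains all coefficients of $\tau(u)$.

For $G$ semiabelian over $\kappa$, the map
$$\delta:G(\mathcal L)\to G(\mathcal L[[\varepsilon]]),\qquad\delta(y)=\tau(y)-y,$$
is a homomorphism with kernel $G(\kappa)$. The *coefficients* of $\delta(y)$ are those of its coordinates in a standard affine chart containing the origin.

**Lemma 3.** *Let $\mathcal M\subset\mathcal L$ be a stable subfield and $\kappa_0=\mathcal M\cap\kappa$. Let $\mathcal A$ be the ring generated by $\mathcal M$ and $\kappa$. Let $y\in G(\mathcal L)$ be rigid over the field $\mathcal M\kappa$.*

*(a) $\mathcal A\cong\mathcal M\otimes_{\kappa_0}\kappa$, and $\mathcal A$ has no nonzero proper stable ideal.*

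*(b) If $\kappa_0$ is algebraically closed and $\delta(y)$ has coefficients in $\mathcal A$, then $Ny\in G(\mathcal A)$ for some $N\geq1$.*

*(c) If $\kappa_0$ is perfect, $G$ is defined over $\kappa_0$, and $\delta(y)$ has coefficients in $\mathcal M$, then $Ny\in G(\mathcal M)+G(\kappa)$ for some $N\ge1$.*

*Proof.* (a) In a nonzero stable ideal of the tensor product, take a nonzero element $\sum u_i\otimes c_i$ with fewest terms, scaled so that $u_1=1$. The higher coefficients of its image under $\tau\otimes1$ have fewer terms, so they vanish. Hence all $u_i\in\kappa_0$, and the element is a unit. Applying this to the kernel of the multiplication map gives the isomorphism.

For (b) and (c), we first show that $Ny\in G(E)$, where $E=\mathcal M\kappa$. Write $\operatorname{loc}(y/E)=Z_f$ with $f$ over $E$. The set $Z_{\tau f}-\delta(y)$ contains $y$. It is cut out over $\operatorname{Frac}E[[\varepsilon]]$, which is linearly disjoint from $\mathcal L$ over $E$. It therefore contains $Z_f$. Both sets have the same number of components, all of the same dimension, so they are equal. By Lemma 2,
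$$\tau\beta(f)=\beta(\tau f)=\beta(f)+N\delta(y).$$
Thus $Ny-\beta(f)\in G(\kappa)$, and $a:=Ny$ lies in $G(E)$.

(b) The ring $\mathcal A$ is the directed union of the rings $\kappa[V]$, where $V$ is a smooth affine $\kappa_0$-variety with $\kappa_0[V]\subset\mathcal M$. Let $T$ be the toric part of $G$. By Weil's extension theorem, the image of $a$ in $G/T$ is an $\mathcal A$-point.

The torsor $G\to G/T$ is Zariski locally trivial. So for each prime $\mathfrak p$ of $\mathcal A$ we can write $a=a_{\mathfrak p}+f_{\mathfrak p}$ with $a_{\mathfrak p}\in G(\mathcal A_{\mathfrak p})$ and $f_{\mathfrak p}\in T(E)$, using only finitely many different $f_{\mathfrak p}$. Then
$$\delta(f_{\mathfrak p})=\delta(a)-\delta(a_{\mathfrak p})\in T(\mathcal A_{\mathfrak p}[[\varepsilon]]).$$
Hence, for a character $\chi$ of $T$, the map $\tau$ multiplies $\chi(f_{\mathfrak p})$ by a unit of $\mathcal A_{\mathfrak p}[[\varepsilon]]$. The nonzero ideal
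$$\{u\in\mathcal A: u\chi(f_{\mathfrak p})\in\mathcal A_{\mathfrak p}\text{ for all }\mathfrak p\}$$
is therefore stable, and so contains $1$. As this holds for all $\chi$, we get $f_{\mathfrak p}\in T(\mathcal A_{\mathfrak p})$. Thus $a\in G(\mathcal A)$.

(c) The point $a$ is defined over $(\mathcal M\otimes B)[1/u]$ for a finitely generated $\kappa_0$-algebra $B\subset\kappa$. Specialize $B$ into a finite Galois extension $\kappa_1\subset\kappa$ of $\kappa_0$, keeping $u$ nonzero. This fixes $\mathcal M$ and commutes with $\tau$. It therefore gives $b\in G(\mathcal M\kappa_1)$ with $\delta(b)=\delta(a)$. The sum $b'\in G(\mathcal M)$ of the conjugates of $b$ satisfies $\delta(b')=[\kappa_1:\kappa_0]\,\delta(a)$. ∎

## 3. Proof of Theorem A

We approximate a point by sums of Frobenius twists of points drawn from short lists, measuring the error by its level. Rigidity produces an essentially best approximation. Finite rank shows that any inexact approximation can be improved.

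### 3.1. The ultraproduct

Suppose the theorem fails for $\Delta$. For each $i\ge1$, choose an example $(K,G,X,\Gamma)$ in which $X\cap\Gamma$ cannot be covered by $w_i^{\,i}$ families of length at most $\dim X$. Here $w_i=2^{r+1}e$ and $q=p^e$. We may assume that $K$ has finite transcendence degree, and we fix a tower $(K_m)$.

Let $\Theta$ be the set of pairs $(i,x)$ with $x\in X\cap\Gamma$ in the $i$-th example. Call $S\subset\Theta$ *coverable* if, for some $c$, every fibre $S_i$ is covered by at most $w_i^c$ such families. Coverable sets form a proper ideal. Choose an ultrafilter $\mathcal U$ on $\Theta$ containing none of them. We shall find a coverable set in $\mathcal U$.

A function on $\Theta$ is *tame* if there are $S\in\mathcal U$ and $c$ such that it takes at most $w_i^c$ values on each $S_i$. We constantly use the following principle:

> A function is tame if it has at most $w_i^{O(1)}$ possible values once $i$ and the values of finitely many tame functions are given.

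"Bounded" and $O(\cdot)$ refer to absolute bounds on a set in $\mathcal U$.

Let $\mathcal K,C,\mathcal Z$ be the ultraproducts of $K,k,\mathbb Z$. For $m\in\mathcal Z$ we have a subfield $\mathcal K_m$ and an automorphism $\varphi^m$ of $\mathcal K$. Put $\mathcal K_\infty=C$. The field $\mathcal K$ may have characteristic zero.

The tame elements form an algebraically closed subfield $M\subset\mathcal K$ and a subgroup $\mathcal Z_0\subset\mathcal Z$. The field $M_n=\varphi^nM$ depends only on the class of $n$ in $\mathcal Z/\mathcal Z_0$. Its elements have level in $(n+\mathcal Z_0)\cup\{\infty\}$. Residues modulo $e$ are tame, so each $M_n$ equals $F^\nu M$ for some $\nu\in\mathcal Z$, where $F^\nu=\varphi^{e\nu}$.

Let $\mathbb F=M\cap\prod_{\mathcal U}\mathbb F_q$. Since complexity is bounded, the defining forms give a commutative algebraic group $G$ over $\mathbb F$ and a closed subset $X$ over $M$. The group $G$ is connected and receives no nonzero homomorphism from $\mathbb G_a$, since a failure would occur almost everywhere. So $G$ is semiabelian. We pass between objects and their ultralimits by Łoś's theorem.

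### 3.2. Independence of Frobenius twists

Let $E$ be the compositum of $C$ and all $M_n$. Let $E_m$ be the compositum of $C$ and all $M_n\cap\mathcal K_m$.

**Lemma 4.** *Let $m\in\mathcal Z\cup\{\infty\}$.*

*(a) $M_n$ and $\mathcal K_m$ are linearly disjoint over their intersection.*

*(b) The family of fields $M_n\mathcal K_m$, for $n\in\mathcal Z/\mathcal Z_0$, is linearly disjoint over $\mathcal K_m$.*

*(c) $E$ and $\mathcal K_m$ are linearly disjoint over $E_m$.*

*Proof.* (a) We may take $n=0$. For $u_1,\dots,u_s\in K$, consider the $K$-span of the $K_m$-linear relations among them. It decreases with $m$, so it takes at most $s+1$ values. Its reduced echelon basis has entries in $K_m$. If the $u_j$ are tame, this basis is tame, whatever $m$ is. This proves (a). The same argument shows that $k$-independent elements are $K_m$-independent for large $m$.

(b) For a finite-dimensional $k$-space $U\subset K$, call $m$ a *jump* if $\dim_{K_{m+1}}K_{m+1}U>\dim_{K_m}K_mU$. There are at most $\dim U$ jumps. We claim that if $U_1,\dots,U_s$ have pairwise disjoint sets of jumps, then the multiplication map
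$$K_mU_1\otimes_{K_m}\dots\otimes_{K_m}K_mU_s\to K$$
is injective for all $m\le\infty$.

This is clear for $m\ll0$. Assume it for $m$. At most one space, say $U_1$, jumps at $m$. For $j\geq2$, a $K_{m+1}$-basis of $K_{m+1}U_j$ stays independent over $K_m$. A relation at stage $m+1$ has the form $\sum u_bb=0$, where $b$ runs over products of these basis elements and $u_b\in K_{m+1}U_1$. Injectivity at $m$ gives $u_b=0$. The case $m=\infty$ follows from the case of large $m$.

Now let $U_j$ be spanned by finitely many elements of $M_{n_j}$. Its jumps lie in $n_j+\mathcal Z_0$. For distinct classes $n_j$ the claim thus applies almost everywhere.

(c) Choose a basis of each $M_n$ over $M_n\cap\mathcal K_m$, containing $1$. By (a) and (b), the finite products of basis elements from distinct classes are $\mathcal K_m$-independent. Over $E_m$ they span a ring with fraction field $E$. ∎

### 3.3. Best approximations

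In this subsection and the next, $G$ is any semiabelian variety over $\mathbb F$, of dimension $g$. Put
$$\Lambda=G(C)+\sum_nG(M_n)\subset G(E).$$
This group is divisible and is preserved by every $F^\nu$.

**Lemma 5.** *For $a\in G(E)$ there is $a^\circ\in\Lambda$ with $\ell(a-b)\le\ell(a-a^\circ)$ for all $b\in\Lambda$.*

*Proof.* Fix a class $n$. Let $E^{(n)}$ be the compositum of $C$ and the $M_{n'}$ for the other classes. By Lemma 4 with $m=\infty$, the fields $M_n$ and $E^{(n)}$ are linearly disjoint over the algebraically closed field $C_n=M_n\cap C$.

So $a$ is a rational map $S_{M_n}\dashrightarrow G$ for some $C_n$-variety $S$ with $C_n(S)\subset E^{(n)}$. Let $a_n\in G(M_n)$ be its value at a $C_n$-point of its domain. For all but finitely many classes we have $a\in G(E^{(n)})$, and then $a_n\in G(C)$. Let $a^\circ$ be the sum of the remaining $a_n$.

Suppose that $b=\zeta+\sum b_n\in\Lambda$ and $a-b\in G(\mathcal K_m)$. By Lemma 4(c), $a-b\in G(E_m)$. Put $M'=M_n\cap\mathcal K_m$. Then $a-b_n$ is rational over both $M'E^{(n)}$ and $M_n(S)$. By linear disjointness these fields intersect in $M'(S)$. Evaluating at the chosen point gives $a_n-b_n\in G(M')\subset G(\mathcal K_m)$. This holds for every $n$, so $a^\circ-b$ and hence $a-a^\circ$ lie in $G(\mathcal K_m)$. ∎

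**Lemma 6.** *Let $x\in G(\mathcal K)$ be rigid over $E$. There are $y\in x+\Lambda$ and an ordinary integer $j\ge0$ such that*
$$\ell(y-b)\le\ell(y)+j\quad\text{for all }b\in\Lambda.\tag{1}$$
*If $\operatorname{char}\mathcal K=0$, one can take $j=0$.*

*Proof.* The sets $\operatorname{loc}(x-b/E)=\operatorname{loc}(x/E)-b$, for $b\in G(E)$, are cut out over $E$ by forms of a single degree $D$. Apply Lemma 2. Their barycentres are $a-Nb$ for some $a\in G(E)$. Choose $b_1\in\Lambda$ with $Nb_1=a^\circ$, and put $y=x-b_1$.

Suppose $b\in\Lambda$ and $x-b\in G(\mathcal K_m)$. By Lemma 4(c), the forms of degree $D$ over $E$ vanishing at $x-b$ have a basis over $E_m$. So $a-Nb\in G(\mathcal K_m)$. Lemma 5 gives $a-Nb_1\in G(\mathcal K_m)$. Hence
$$Ny=N(x-b)-(a-Nb)+(a-Nb_1)\in G(\mathcal K_m).$$
Each $K_m$ is separably closed, so (S2) gives $\ell(y)\ge m-j$, where $j$ is the largest integer with $p^j\le N^{2g}$. ∎

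### 3.4. Improving an approximation

**Proposition 7.** *Let $x\in G(\mathcal K)$ be rigid over $E$. Suppose that $x$ lies almost everywhere in a tame group of rank $O(r+1)$. Then $x\in\Lambda$.*

*Proof.* Take $y$ and $j$ from Lemma 6, and suppose $y\notin G(C)$.

The endomorphism $F$ satisfies an integer polynomial of degree at most $2g$ with nonzero constant term. Also, $x-y$ is a constant point plus finitely many twists $F^\nu a$ of tame points $a$. Let $\Gamma'$ be the division group of the $\mathbb Z[F]$-module generated by these $a$ and the given group. Then $\Gamma'$ is tame, has rank $O(r+1)$, is stable under $F^{\pm1}$, and contains $y$.

Applying some $F^\nu$ preserves (1) and rigidity over $E$. So we may assume $0\le m:=\ell(y)<e$. Then $m$ is tame, and so is $\Gamma_m=\Gamma'\cap G(K_m)$.

It suffices to show that **the class of $y$ modulo $G(K_{m+j+1})$ is tame**. A tame representative $b\in G(M)$ of that class then contradicts (1).

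*Case 1: $\operatorname{char}\mathcal K=p>0$.* By (S3), the image of $\Gamma_m$ modulo $G(K_{m+j+1})$ is killed by $p^{j+1}$. By (S2), its order is $p^{O(r+1)}$. Since $p$ is fixed, the class is tame.

*Case 2: $\operatorname{char}\mathcal K=0$, so $j=0$.* Consider the derivations $\partial=\sum\lambda_l\,\partial/\partial(t_l^{p^m})$ of $K_m$, with $\lambda_l\in k$. They satisfy $\partial^p=0$. Each gives a logarithmic derivative
$$\operatorname{dl}:G(K_m)\to\operatorname{Lie}(G)\otimes K_m.$$
The image of $\Gamma_m$ modulo $G(K_{m+1})$ is an $\mathbb F_p$-space of dimension $O(r+1)$. Since $k$ is infinite, we can choose $\partial$, tamely, so that $\operatorname{dl}$ is injective on this finite group. It remains to show that $\omega=\operatorname{dl}(y)$ is tame.

On $\mathcal K_m$ put $\tau=\exp(\varepsilon\partial)$. This field is algebraically closed of characteristic zero, so its field of constants $\kappa\supset\mathcal K_{m+1}$ is algebraically closed.

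Let $R\subset\mathcal K_m$ be the ring of elements $P(\xi)$, where $P$ is a tame polynomial over $K_m$ of bounded degree in $O(r+1)$ variables, and $\xi$ is an arbitrary vector over $k$. The ring $R$ is $\partial$-stable. It contains $C$, $M\cap\mathcal K_m$ and the coordinates of $\omega$. Put $\mathcal M=\operatorname{Frac}R$. The formal logarithm of $\delta(y)$ is $\sum_{l\ge1}\partial^{l-1}(\omega)\varepsilon^l/l!$, so $\delta(y)$ has coefficients in $\mathcal M$.

For $n\notin\mathcal Z_0$, no element of $M_n$ has level $m$. Thus $M_n\cap\mathcal K_m\subset\kappa$, and so $E_m\subset\mathcal M\kappa$. By Lemma 4(c), $y$ is rigid over $E_m$, hence over $\mathcal M\kappa$. Lemma 3(c) now gives $N\geq1$ and $b\in G(\mathcal M)$ with $\operatorname{dl}(b)=N\omega$.

Write $b=[P(\xi)]$ in homogeneous coordinates, and $\omega=Q(\xi)$. Here $P,Q$ are tame tuples of polynomials of bounded degree in $\rho=O(r+1)$ variables. Consider
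$$Z=\{\xi'\in k^\rho:\ [P(\xi')]\in G,\ \operatorname{dl}[P(\xi')]=NQ(\xi')\}.$$
Restrict $Z$ to an open set containing $\xi$ on which $\operatorname{dl}$ is given by one rational formula. Expand the equations in a $k$-basis of $K_m$. This shows that the tame set $Z$ is open in a closed set defined by polynomials of bounded degree. By Bézout's inequality it has $2^{O(r+1)}$ irreducible components. So it suffices to show that $Q$ is constant on each component, or equivalently that $Q(Z)$ is finite.

Let $L$ be generated over $k$ by the coefficients of $P$. The set $NQ(Z)$ lies in $\operatorname{dl}G(L)$ and in a finite-dimensional $k$-space, and $p\nmid N$ almost everywhere. Let $T$ be the toric part of $G$ and $A=G/T$. By Lang–Néron, $A(L)/A(k)$ is finitely generated. Since $\operatorname{dl}$ kills $G(k)$ and $pG(L)$, the subgroup $\operatorname{dl}T(L)$ has finite index in $\operatorname{dl}G(L)$.

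It is therefore enough to know that $\mathbb F_p$-independent elements $v_l=\partial u_l/u_l$ are $k$-independent. This is Cartier's argument. Jacobson's formula gives $v_l^p=-\partial^{p-1}v_l$. A shortest relation $\sum c_lv_l=0$ with $c_1=1$ thus implies $\sum c_l^{1/p}v_l=0$. Subtracting forces all $c_l\in\mathbb F_p$. ∎

### 3.5. Conclusion

Return to the original $G$. Let $x\in X(\mathcal K)$ be the class of the function $(i,x)\mapsto x$. Put $W=\operatorname{loc}(x/MC)\subset X$, and let $H$ be its reduced connected stabilizer.

By (S1), $H$ is defined over a finite extension of $\mathbb F$. In particular it is tame. Replace $q$ by a fixed power so that $H$ is defined over $\mathbb F$. This does not change tameness, and families for a power of $F$ lie in families for $F$.

The image of $x$ in $G/H$ is rigid over $MC$, hence over $E$. Apply Proposition 7 to it and lift. We obtain
$$x\in a_0+F^{\nu_1}a_1+\dots+F^{\nu_s}a_s+\zeta+H,\qquad a_j\in G(M),\quad\zeta\in G(C),$$
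where the $e\nu_j$ lie in distinct nonzero classes modulo $\mathcal Z_0$. We may assume that $a_1,\dots,a_s$ are nonconstant modulo $H$.

Let $W_j=\operatorname{loc}(F^{\nu_j}a_j/C)$. By Lemma 4(b), the tuple $(F^{\nu_j}a_j)_j$ is generic in $\prod W_j$ over $MC$. Therefore
$$a_0+\zeta+W_1+\dots+W_s+H\subset W\subset X,\tag{2}$$
and the left side is dense in $W$.

Modulo $H$, each $W_j$ has positive dimension. Adding it must raise the dimension of the partial sum, since otherwise $W_j-W_j$ would stabilize $W/H$. So $s+\dim H\le\dim X$.

Almost everywhere, (2) holds and $W_j$ is a $k$-closed set containing $F^{\nu_j}a_j$. It then contains $F^{\nu_j}V_j$, so $\zeta\in Y_\nu$. Thus $x$ lies almost everywhere in the Frobenius family of the tame datum $(H;a_0,\dots,a_s)$. This gives a coverable set in $\mathcal U$, a contradiction. ∎

## 4. Proof of Theorem B

By [GM], we may assume that $G$ and $X$ are defined over a finitely generated field $L$, that $\Gamma\subset G(L^{\rm per})$, and that $K=\overline L$. Passing to a quotient of $G$, we may assume that $X$ has finite stabilizer.

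Call a semiabelian variety *isotrivial* if it is isogenous to one defined over $k$. By (S1), sums of isotrivial subvarieties are isotrivial. So $G$ has a largest isotrivial semiabelian subvariety $H$.

Choose an isogeny $\iota:G'\to H$ with $G'$ defined over $\mathbb F_{p^e}$, and let $F$ be the Frobenius of $G'$. After dividing by the points of the kernel and enlarging $e$, we may assume that $\iota$ is bijective. There is then a bijective homomorphism $h:H\to G'$ with $h\iota=F^s$ for some $s$.

A subvariety $X$ with finite stabilizer is special if and only if
$$X=\gamma+\iota(X_0)\quad\text{for some }k\text{-closed }X_0\subset G'.\tag{3}$$
Indeed, $\iota(X_0)=h^{-1}(F^sX_0)$. Conversely, if $X$ is special, then $G_1\to G_0$ is an isogeny. So $G_1\subset H$, and pulling back along $\iota$ gives (3) by (S1).

We prove (3) by induction on $\dim X$, for all finite-rank $\Gamma$ that are rational over the perfect closure of a finite extension of $L$. Choose the tower $(K_m)$ so that $G,X,H,\iota,h$ are defined over $K_0$. For this, take $p$-power roots of a transcendence basis of $L$.

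For $m\le0$, the field $L^{\rm per}\cap K_m$ is finitely generated. Over such a field, finite-rank groups of points of $G$ are finitely generated. This follows from Lang–Néron and the fact that the multiplicative group of the field is free modulo finite torsion. So if some $X\cap\Gamma\cap G(K_m)$ is dense in $X$, Hrushovski's theorem gives (3). This covers $\dim X=0$.

Assume now that none of these sets is dense. As $K$ is countable, we can choose $x_j\in X\cap\Gamma$ so that every proper closed subset of $X$ contains only finitely many terms. Then $\ell(x_j)\to-\infty$. Let $n_j$ be the least multiple of $e$ for which $x_j$ is $K_{-n_j}$-rational. Passing to a subsequence, assume that the $n_j$ are positive and increasing, with $n_{j+1}-n_j\to\infty$.

Let $G_j,H_j,\iota_j,h_j,y_j$ be the images of $G,H,\iota,h,x_j$ under $\varphi^{n_j}$. Then $G_j$ is defined over $K_{n_j}$, and $y_j\in G_j(K_0)$ is not $K_e$-rational.

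Let $\tau:K_0\to K_0[[\varepsilon_1,\dots,\varepsilon_d]]$ be the Taylor map $t_l\mapsto t_l+\varepsilon_l$. For $n\geq0$, an element lies in $K_n$ exactly when $\tau$ fixes it modulo $(\varepsilon_1^{p^n},\dots,\varepsilon_d^{p^n})$.

Take a nonprincipal ultrapower over $\mathbb N$, denoted by a star. Extend $\tau$ coefficientwise to $\mathcal L={}^*K_0$. Its constants are
$$\kappa=\bigcap_{n\in\mathbb N}{}^*K_n.$$
This field is perfect and separably closed, hence algebraically closed. By Lemma 3(a) with $\mathcal M=K_0$, the fields $K$ and $\kappa$ are algebraically independent over $k$.

Our sequences extend to indices $\alpha\in{}^*\mathbb N$. Let $\alpha$ be infinite. Then $G_\alpha$ is defined over $\kappa$, and $y_\alpha\in G_\alpha(\mathcal L)\setminus G_\alpha(\kappa)$. The point $x_\alpha$ is generic in $X$ over $K$, and $K\subset\varphi^{-n_\alpha}\kappa$. By Lemma 1, $y_\alpha$ is rigid over $\kappa$.

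**Step 1. The coefficients of all the $\delta(y_\alpha)$, for $\alpha$ infinite, span a $\kappa$-space of countable dimension.**

Fix $i$. Take finitely many ordinary indices $j$, and an integer $n$ with $p^n\ge i$ and $n\le n_j$ for all of them. By (S2), these $x_j$ lie in a group generated by $\rho=r+2g$ elements, where $r=\operatorname{rank}\Gamma$ and $g=\dim G$. So $(x_j)$ lies in the image of a homomorphism from $G^\rho$ given by an integer matrix.

Twist by $\varphi^n$, and compose with the relative Frobenius maps $\varphi^nG\to G_j$. These maps are defined over $K_n$. It follows that $y=(y_j)$ lies in a smooth $K_n$-subgroup $B\subset\prod G_j$ of dimension at most $g\rho$.

Modulo $(\varepsilon)^i$, the map $\tau$ is $K_n$-linear. So $\tau(y)-y$ is a point of $B$ reducing to the origin. In other words, it is a $K_n$-algebra map
$$\mathcal O_{B,0}/\mathfrak m^i\to K_0[\varepsilon]/(\varepsilon)^i.$$
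The source has dimension at most $\binom{g\rho+i}{i}$. Hence the coefficients of order less than $i$ of all these $\tau(y_j)-y_j$ span a $K_n$-space of dimension at most $\binom{g\rho+i}{i}\binom{d+i}{i}$. This bound does not depend on the number of indices.

Transfer the bound to finitely many infinite indices $\alpha$, with $n=\min n_\alpha$. Since ${}^*K_n\subset\kappa$, the coefficients of order less than $i$ span a finite-dimensional $\kappa$-space. This proves Step 1.

**Step 2. For all but countably many infinite $\alpha$, there is $c_\alpha\in G_\alpha(\kappa)$ with $y_\alpha-c_\alpha\in H_\alpha$. The points $a_\alpha=h_\alpha(y_\alpha-c_\alpha)$ lie in countably many classes of $G'(\mathcal L)/G'(\kappa)$.**

Choose a countable stable field $\mathcal M\subset\mathcal L$ containing a basis of the space in Step 1, with $\kappa_0=\mathcal M\cap\kappa$ algebraically closed. By Lemma 3(b), some multiple $Ny_\alpha$ is a morphism $V_\kappa\to G_\alpha$. Here $V$ is one of the countably many smooth affine varieties with $\kappa_0[V]\subset\mathcal M$.

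Let $V_\kappa\to B_V$ be the semiabelian Albanese morphism [Se]. Every morphism from $V_\kappa$ to a semiabelian variety factors through it, by a homomorphism followed by a translation. View it as a point $P_V\in B_V(\mathcal L)$. Then
$$Ny_\alpha\in\psi_\alpha(P_V)+G_\alpha(\kappa)$$
for a homomorphism $\psi_\alpha:B_V\to G_\alpha$. By (S1), its image is $\varphi^{n_\alpha}H'$ for a semiabelian $K$-subvariety $H'\subset G$.

There are only countably many triples $(V,(\ker\psi_\alpha)^0_{\rm red},H')$. So all but countably many $\alpha$ share their triple with another infinite index $\alpha'$. Call such $\alpha$ *good*.

For good $\alpha$, the varieties $\varphi^{n_\alpha}H'$ and $\varphi^{n_{\alpha'}}H'$ are isogenous as algebraic groups over ${}^*K$. Hence $H'$ is isogenous to $\varphi^nH'$, where $n=|n_\alpha-n_{\alpha'}|$ is infinite. The latter variety is defined over $\kappa$.

Spread it out over a $k$-variety $S$ with $k(S)\subset\kappa$. Since $K$ and $\kappa$ are independent over $k$, the isogeny spreads out over a $K$-variety dominating $S_K$. The image of that variety contains a $k$-point of $S$. Specializing there shows that $H'$ is isotrivial, so $H'\subset H$.

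The group $G_\alpha(\kappa)$ is divisible and contains all torsion, so $c_\alpha$ exists. Moreover,
$$Na_\alpha\in(h_\alpha\psi_\alpha)(P_V)+G'(\kappa).$$
The group $\operatorname{Hom}(B_V,G')$ is countable, and $G'(\mathcal L)/G'(\kappa)$ is torsion-free. This proves Step 2.

**Step 3. For good $\alpha$, the coefficients of $\delta(a_\alpha)$ lie in $K_0$.**

Fix $i$. For ordinary $j$ put
$$u_j=h_j\bigl(\tau(y_j)-y_j\bmod(\varepsilon)^i\bigr)\in G'\bigl(K_0[\varepsilon]/(\varepsilon)^i\bigr)$$
when $p^{n_j}\geq i$ and the argument lies in $H_j$. Otherwise put $u_j=0$.

For good $\alpha$ we have $u_\alpha=\delta(a_\alpha)\bmod(\varepsilon)^i$. By Step 2, the map $\alpha\mapsto u_\alpha$ takes only countably many values on ${}^*\mathbb N$. But the ultrapower of an infinite set is uncountable. So the sequence $(u_j)$ takes finitely many values, and each $u_\alpha$ is one of them. This proves Step 3.

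**Step 4. Lowering the dimension.**

Fix a good $\alpha$; one exists because ${}^*\mathbb N$ is uncountable. By Lemma 1, $a_\alpha$ is rigid over $\kappa$, hence over $K_0\kappa$. Lemma 3(c) with $\mathcal M=K_0$, together with divisibility, gives $a\in G'(K)$ with $a_\alpha\in F^sa+G'(\kappa)$.

Since $h_\alpha\iota_\alpha=F^s$, we get $y_\alpha-\iota_\alpha(a)\in G_\alpha(\kappa)$. In particular $a\notin G'(k)$. Apply $\varphi^{-n_\alpha}$, and put $\kappa'=\varphi^{-n_\alpha}\kappa\supset K$. Then
$$x_\alpha=z+\iota(a'),\qquad a'=F^{-n_\alpha/e}a,\qquad z\in G(\kappa').$$

By independence, $\operatorname{loc}(a/\kappa)=\operatorname{loc}(a/k)$. This variety is defined over a finite field. Hence so is its twist $V'=\operatorname{loc}(a'/\kappa')$, which is irreducible of positive dimension.

Since $X$ and $z$ are defined over $\kappa'$, we have $z+\iota(V')\subset X$. Thus $Z=\operatorname{loc}(z/K)$ satisfies $Z+\iota(V')\subset X$. This sum contains $x_\alpha$, so it is dense in $X$.

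It follows that the stabilizer of $Z$ is finite. Also $\dim Z<\dim X$. Otherwise $X=Z+\iota(v)$ for every $v\in V'$, and $X$ would have infinite stabilizer.

Finally, $z\in{}^*\Gamma'$ for $\Gamma'=\Gamma+\iota(\mathbb Z[F^{\pm1}]a)$. So $Z\cap\Gamma'$ is dense in $Z$. The group $\Gamma'$ has finite rank and is rational over the perfect closure of a finite extension of $L$. By induction, $Z=\gamma+\iota(Z_0)$ with $Z_0$ closed over $k$. Therefore
$$X=\gamma+\iota\bigl(\overline{Z_0+V'}\bigr),$$
which is (3). ∎

## 5. Two consequences

**Corollary C.** *Let $G$ be any semiabelian variety over $K$, let $X\subset G$ be closed, and let $\Gamma\subset G(K)$ have finite rank. Then $X\cap\Gamma$ is a finite union of sets $\Gamma\cap(\gamma+h^{-1}\mathcal F)$ with $\gamma+h^{-1}\mathcal F\subset X$. Here $\gamma\in\Gamma$, the homomorphism $h$ maps a semiabelian subvariety $G_1\subset G$ onto a semiabelian variety $G_0$ defined over a finite field, and $\mathcal F$ is a Frobenius family in a subvariety of $G_0$.*

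*Proof.* By Theorem B, each component $X'$ of the closure of $X\cap\Gamma$ is special. Choose $\gamma\in X'\cap\Gamma$. Then $X'=\gamma+h^{-1}(X_1)$ for a translate $X_1$ of $X_0$. Apply Theorem A to $X_1$ and $h(\Gamma\cap G_1)$. ∎

**Corollary D.** *For each $n$ there is $c_n$, independent of $p$, with the following property. Let $b_1,\dots,b_n\in K^\times$, and let $\Gamma\subset(K^\times)^n$ have rank $r$. The solutions in $\Gamma$ of $b_1x_1+\dots+b_nx_n=1$ with no vanishing subsum lie in at most $c_n^{r+1}$ sets of the form*
$$\bigl\{\zeta\,u_0\,u_1^{p^{\nu_1}}\cdots u_s^{p^{\nu_s}}:\ \zeta\in(k^\times)^n,\ \nu\in\mathbb Z^s\bigr\},\qquad u_j\in(K^\times)^n,\quad s\le n-1.$$

*Proof.* Apply Theorem A to $\mathbb G_m^n$ over $\mathbb F_p$. The complexity is bounded in terms of $n$ alone. Suppose a coset $xH$ of a nontrivial subtorus lies in the hyperplane. Grouping the terms by their characters on $H$ gives a vanishing subsum at $x$. So only families with $H$ trivial are needed. ∎
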